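\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\FIID}{\mathsf{FIID}}
\newcommand{\MEAS}{\mathsf{MEASURE}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title{On removing randomness from local problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
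We compare two ways of solving a locally checkable labeling problem on a
countable group $\Gamma$: as a factor of iid, and measurably on all free Borel
actions of $\Gamma$. We prove that the two are equivalent when $\Gamma$ is
amenable, whether or not the measures are required to be invariant. This
settles an open problem for $\Z^n$, $n\geq 2$. We also prove that independent
random labels never help to solve a local problem on a hyperfinite graphing.
The proofs place copies of one finite pattern on marker regions and repair the
result by concentration of measure. For nonabelian free groups the equivalence
fails: the generic measure preserving action of $\F_n$ has no measurable
perfect matching. This answers a question of Kun and T\'oth.
\end{abstract}

\maketitle

\section{Introduction}

Borel combinatorics, which goes back to Kechris, Solecki and Todorcevic
\cite{KST}, asks when a combinatorial problem can be solved definably on all
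orbits of a group action at once. Probability theory asks a parallel question:
when can the problem be solved on the group by an equivariant rule applied to
independent random labels? The second question is a special case of the first,
and in general the randomness is a real advantage. In this paper we show that
it is no advantage for amenable groups.

The problems we consider are the {\em locally checkable labeling problems}, or
{\em local problems} for short. A local problem on a countable group $\Gamma$
is a triple $\Pi=(W,\Lambda,\sA)$, where $W\subseteq\Gamma$ is finite,
$\Lambda$ is a finite set of labels, and $\sA\subseteq\Lambda^W$. We may assume
that $1\in W$. If $\Gamma$ acts on $X$, then $f\colon X\to\Lambda$ is {\em
correct} at $x$ if the map $w\mapsto f(w\cdot x)$ belongs to $\sA$, and $f$ is a
{\em solution} if it is correct everywhere. Proper colorings, perfect matchings
and tilings by finitely many shapes are examples. The solutions on $\Gamma$
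itself form a subshift of finite type $Y_\Pi\subseteq\Lambda^\Gamma$.

Following Berlow, Bernshteyn, Lyons and Weilacher \cite{BBLW}, we write
$\Pi\in\MEAS(\Gamma)$ if for every free Borel action of $\Gamma$ on a standard
Borel space $X$ and every Borel probability measure $\mu$ on $X$ there is a
$\mu$-measurable solution. The measure need not be invariant. We write
$\Pi\in\FIID(\Gamma)$ if there is a measurable solution on the free part of the
Bernoulli shift $[0,1]^\Gamma$; this is a {\em factor of iid} solution. Thus
$\MEAS(\Gamma)\subseteq\FIID(\Gamma)$. Greb\'{\i}k and Rozho\v{n} \cite{GR1}
proved that equality holds for $\Z$, and Kun \cite{Kun} proved that it fails for
$(\Z/2\Z)^{*d}$, $d\geq 3$. The cases of $\Z^n$ and of the free groups $\F_n$,
$n\geq 2$, are stated as open problems in \cite[\S1.3]{BBLW}; see also
\cite[Remark 2.11]{GR2}. Our main theorem decides both.

\begin{thm}\label{thm:main}
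For every countable amenable group $\Gamma$ we have
$\FIID(\Gamma)=\MEAS(\Gamma)$. On the other hand, if $\Gamma$ contains a
nonabelian free group, then $\FIID(\Gamma)\neq\MEAS(\Gamma)$.
\end{thm}

In dynamical terms, the first part says the following. If a subshift of finite
type over an amenable group carries a measure which is a factor of a Bernoulli
shift, then every free measure preserving action admits a measurable
equivariant map into that subshift. This includes the actions of entropy zero.
For the second part we prove that the generic measure preserving action of
$\F_n$ has no measurable perfect matching. Kun and T\'oth \cite{KT} constructed
a free action of $\F_n$ whose only square integrable circulations are those
coming from the generators, and they asked whether some free measure preserving
action has no measurable perfect matching.

When the measure is invariant, the group can be dispensed with. The terms in
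the next statement are defined in Section~\ref{sec:graphings}.

\begin{thm}\label{thm:graphing}
If a local problem on a hyperfinite graphing has a factor of iid solution, then
it has a measurable solution.
\end{thm}

The difficulty in both theorems is to make no errors. By results of Ab\'ert and
Weiss \cite{AW} and of Hatami, Lov\'asz and Szegedy \cite{HLS}, a factor of iid
solution gives labelings which are correct outside sets of arbitrarily small
measure, even without amenability. Exact solutions have been obtained from
randomized solutions of special forms, such as the fast distributed algorithms
of \cite{Ber} and the randomized toast algorithms of \cite{GR2}, and for
particular problems, such as the matching problems of \cite{BKS}. A general
factor of iid has none of this structure. Indeed, by \cite{BBLW} there are
problems in $\FIID(\Z^n)$ with no finitary solution.

Our method has parallels in the work of Gao and Jackson \cite{GJ} on regulated
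partitions. They pair their Borel result with a finite extension problem, and
their forcing argument places translates of a single finite condition at all
positions of a partial tiling. Here similar devices serve to construct solutions
rather than to rule them out. We place translates of a single finite piece of a
solution on all regions of a marker partition. Unlike Cohen conditions with
disjoint domains, these copies are incompatible along the boundaries of the
regions. The following finite extension theorem says that the damage can be
repaired cheaply. Here $\partial T$ is the set of $t\in T$ with
$WW^{-1}t\not\subseteq T$.

\begin{thm}\label{thm:finitary}
Let $\nu$ be the law on $Y_\Pi$ of a factor of iid solution of $\Pi$. For every
$\eps>0$ there is $\delta>0$ such that for each finite $T\subseteq\Gamma$ with
$|\partial T|\leq\delta|T|$ there is a single pattern $w\in\Lambda^T$ with the
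following property. For all $y$ outside a set of $\nu$-measure at most $\eps$,
some element of $Y_\Pi$ agrees with $y$ outside $T$ and agrees with $w$ at no
fewer than $(1-\eps)|T|$ points of $T$.
\end{thm}

Several ingredients are borrowed. The extension theorem rests on Marton's
coupling inequality \cite{Mar}; such concentration properties of factors of iid
are classical \cite{MS}. We compose the repairs from large scales to small
ones, as in the coupling from the past of Propp and Wilson \cite{PW}. The
passage from a randomized Borel construction to an arbitrary measure follows
\cite{Ber} and \cite{BBW}. For free groups we adapt Kun's idea \cite{Kun} of
adjoining a height coordinate to a finite graph.

In Section~\ref{sec:repairs} we define repairs and give a criterion for a
sequence of them to converge. Section~\ref{sec:extension} contains the
extension theorem. In Section~\ref{sec:markers} we construct the marker
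regions, and in Section~\ref{sec:amenable} we prove the first part of
Theorem~\ref{thm:main}. Section~\ref{sec:graphings} treats graphings.
In Section~\ref{sec:free} we prove the second part of Theorem~\ref{thm:main},
and Section~\ref{sec:remarks} collects some consequences and a question.

\section{Constraint Systems and Repairs}\label{sec:repairs}

We begin in a setting which covers both groups and graphs.

\begin{defn}
Let $V$ be a countable set and $\Lambda$ a finite set. A {\em constraint
system} on $V$ is a countable family of pairs $(W_j,\sA_j)$, where
$W_j\subseteq V$ is a finite set, called a {\em window}, and
$\sA_j\subseteq\Lambda^{W_j}$. Let $T\subseteq V$ be finite.
\begin{enumerate}
\item A {\em solution} is a map $y\in\Lambda^V$ with $y|_{W_j}\in\sA_j$ for all
$j$.
\item A pattern $z\in\Lambda^T$ is {\em valid} if $z|_{W_j}\in\sA_j$ whenever
$W_j\subseteq T$.
\item The {\em boundary} $\partial T$ is the set of points of $T$ which lie in
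some window not contained in $T$.
\item If $z$ and $w$ are defined on $T$, then
$d_T(z,w)=|\{t\in T\colon z(t)\neq w(t)\}|$.
\end{enumerate}
\end{defn}

A local problem $\Pi$ on $\Gamma$ is a constraint system on $V=\Gamma$ with
windows $W\gamma$, $\gamma\in\Gamma$. Its set of solutions is $Y_\Pi$, and
$\partial T$ is the set defined in the introduction. The shift action is
$(\gamma\cdot y)(\delta)=y(\delta\gamma)$, and it preserves $Y_\Pi$.

\begin{defn}\label{def:repair}
Let $T\subseteq V$ be finite, and fix a linear order on $\Lambda^T$. Let $y$ and
$w$ be defined on $T$. Among the valid $z\in\Lambda^T$ which agree with $y$ on
$\partial T$, let $\rho_T(y,w)$ be the first one which minimizes $d_T(z,w)$. If
there is no such $z$, let $\rho_T(y,w)=y|_T$.

Let $\sP$ be a partition of $V$ into finite sets and let $L\in\Lambda^V$. The
{\em repair operator} of $(\sP,L)$ is the map $R\colon\Lambda^V\to\Lambda^V$
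given by
$$ R(y)|_T=\rho_T(y,L)\quad\mbox{for all } T\in\sP. $$
\end{defn}

Thus $R(y)$ is as close to $L$ as the values of $y$ on the boundaries allow.

\begin{lem}\label{lem:glue}
Let $y$ be a solution and let $\sP$ be a partition of $V$ into finite sets.
Suppose $z\in\Lambda^V$ is such that for each $T\in\sP$, $z|_T$ is valid and
agrees with $y$ on $\partial T$. Then $z$ is a solution. In particular, repair
operators map solutions to solutions.
\end{lem}

\begin{proof}
If a window lies within an element of $\sP$, then its constraint holds by
validity. Otherwise each of its points is on the boundary of an element of
$\sP$, so $z=y$ on the window. For the last statement, note that $y|_T$ is
itself a candidate for $\rho_T(y,L)$.
\end{proof}

\begin{lem}\label{lem:converge}
Let $N_1\subseteq N_2\subseteq\cdots$ be finite subsets of $V$. For $k\geq 1$
let $L_k\in\Lambda^V$, and let $R_k\colon\Lambda^V\to\Lambda^V$ be a map which
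sends solutions to solutions and is such that $R_k(y)|_{N_k}$ is determined by
$y|_{N_{k+1}}$. Suppose that for all sufficiently large $k$,
\begin{enumerate}
\item[(A$_k$)] $L_k|_{N_k}$ extends to a solution, and
\item[(B$_k$)] $R_k(L_{k+1})$ agrees with $L_k$ on $N_k$.
\end{enumerate}
Let $g_k=R_1R_2\cdots R_{k-1}(L_k)$. Then $g_k|_{N_1}$ is eventually constant,
and its eventual value extends to a solution.
\end{lem}

\begin{proof}
By induction, $R_1\cdots R_{k-1}(y)|_{N_1}$ is determined by $y|_{N_k}$. Since
$g_{k+1}=R_1\cdots R_{k-1}(R_k(L_{k+1}))$, condition (B$_k$) gives
$g_{k+1}|_{N_1}=g_k|_{N_1}$. If $y$ is a solution as in (A$_k$), then $g_k$
agrees on $N_1$ with the solution $R_1\cdots R_{k-1}(y)$.
\end{proof}

\section{The Extension Problem for Factors of iid}\label{sec:extension}

Let $I$ be a countable set and let $\bP$ be the fair coin measure on $2^I$. We
write $H$ for Shannon entropy, with natural logarithms. The first lemma is due
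to Marton \cite{Mar}, and we include its proof.

\begin{lem}\label{lem:marton}
Let $U\subseteq I$ be finite and let $A\subseteq 2^I$ have measure $p>0$. There
is a random pair $(\omega,\omega')$ such that $\omega$ has law $\bP$, $\omega'$
has law $\bP(\,\cdot\mid A)$, and
$$ \bE\, d_U(\omega,\omega')\leq\sqrt{\tfrac12|U|\log(1/p)}. $$
\end{lem}

\begin{proof}
Write $U=\{1,\dots,\ell\}$ and let $r_1,\dots,r_\ell$ be independent and
uniform in $[0,1]$. Suppose $\omega'_1,\dots,\omega'_{i-1}$ have been chosen.
Let $q_i$ be the conditional probability under $\bP(\,\cdot\mid A)$ that the
$i$-th bit is $1$, given these values. Put $\omega_i=1$ iff $r_i<1/2$, and
$\omega'_i=1$ iff $r_i<q_i$. Choose the bits outside $U$ according to the
respective conditional laws. Then $\omega$ and $\omega'$ have the required
laws, and $\omega_i\neq\omega'_i$ with probability $\bE|q_i-1/2|$.

Each value of $\omega'|_U$ has probability at most $2^{-\ell}/p$, so
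$H(\omega'|_U)\geq \ell\log2-\log(1/p)$. By Pinsker's inequality and the chain
rule,
$$ 2\sum_{i}\bE(q_i-\tfrac12)^2\leq\sum_i\bE\big(\log 2-H(q_i,1-q_i)\big)
=\ell\log 2-H(\omega'|_U)\leq\log(1/p). $$
Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{thm}\label{thm:extension}
Fix a constraint system on $V$. Let $\Phi\colon2^I\to\Lambda^V$ be a measurable
map whose value is almost surely a solution, and let $\nu$ be its law. Let
$T\subseteq V$ be finite. For each $t\in T$ let $\psi_t\colon2^I\to\Lambda$
depend only on the bits in a set $I_t$, and let
$$ \eta(t)=\bP\{\omega\colon\Phi(\omega)(t)\neq\psi_t(\omega)\}. $$
Suppose that each $I_t$ has at most $m$ elements and that each $i\in I$ belongs
to at most $m$ of the sets $I_t$. If $y$ and $w$ are independent with law
$\nu$, then
$$ \bE\, d_T(\rho_T(y,w),w)\leq 2\sum_{t\in T}\eta(t)+C_m\sqrt{|T|\,|\partial T|}, $$
where $C_m=\sqrt{\frac12m^3\log|\Lambda|}$.
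\end{thm}

\begin{proof}
For $\xi\in\Lambda^{\partial T}$ let
$A_\xi=\{\omega\colon\Phi(\omega)|_{\partial T}=\xi\}$ and $p_\xi=\bP(A_\xi)$.
We consider only those $\xi$ with $p_\xi>0$. Let $D_\xi(w)$ be the least value
of $d_T(z,w)$ over valid patterns $z\in\Lambda^T$ extending $\xi$. By
independence, the expectation to be estimated equals
$\sum_\xi p_\xi\,\bE D_\xi(w)$.

Let $U=\bigcup_{t\in T}I_t$, so that $|U|\leq m|T|$. For each $\xi$ let
$(\omega,\omega^\xi)$ be given by Lemma~\ref{lem:marton} for $U$ and $A_\xi$.
Then $\Phi(\omega)$ has law $\nu$, and almost surely $\Phi(\omega^\xi)|_T$ is a
valid pattern extending $\xi$. Therefore
$$ \bE D_\xi(w)\leq\bE\, d_T(\Phi(\omega^\xi),\Phi(\omega)). $$
If $\Phi(\omega^\xi)(t)\neq\Phi(\omega)(t)$, then at least one of the following
holds:
\begin{enumerate}
\item[(i)] $\Phi(\omega)(t)\neq\psi_t(\omega)$;
\item[(ii)] $\Phi(\omega^\xi)(t)\neq\psi_t(\omega^\xi)$;
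\item[(iii)] $\omega$ and $\omega^\xi$ differ somewhere on $I_t$.
\end{enumerate}
We sum the probabilities of these events over $t\in T$ and average over $\xi$
with weights $p_\xi$. Case (i) contributes $\sum_t\eta(t)$. So does case (ii),
because $\sum_\xi p_\xi\bP(\,\cdot\mid A_\xi)=\bP$. The number of $t$ satisfying
(iii) is at most $m\,d_U(\omega,\omega^\xi)$. By Jensen's inequality, case
(iii) therefore contributes at most
$$ m\sum_\xi p_\xi\sqrt{\tfrac12m|T|\log(1/p_\xi)}
\leq m\sqrt{\tfrac12m|T|\,H\big((p_\xi)_\xi\big)}. $$
Finally, $H((p_\xi)_\xi)\leq|\partial T|\log|\Lambda|$.
\end{proof}

We now specialize to groups. Let $\Pi\in\FIID(\Gamma)$, and identify
$[0,1]^\Gamma$ with $2^{\Gamma\times\N}$ as a measure space. Let $\varphi$ be a
Borel function which agrees almost everywhere with a solution, and define
$\Phi(\omega)(\gamma)=\varphi(\gamma\cdot\omega)$. Then $\Phi$ is equivariant,
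and its law $\nu$ is a shift invariant measure concentrated on $Y_\Pi$. We fix
$\Pi$ and $\nu$ until the end of Section~\ref{sec:amenable}.

\begin{cor}\label{cor:extension}
For every $\eps>0$ there is $C>0$ such that for all finite $T\subseteq\Gamma$,
if $y$ and $w$ are independent with law $\nu$, then
$$ \bE\, d_T(\rho_T(y,w),w)\leq\eps|T|+C|\partial T|. $$
\end{cor}

\begin{proof}
Choose a function $\psi$ which depends only on a finite set $S\times J$ of bits
and satisfies $\bP(\varphi\neq\psi)\leq\eps/4$. Apply
Theorem~\ref{thm:extension} with $\psi_t(\omega)=\psi(t\cdot\omega)$,
$I_t=St\times J$ and $m=|S||J|$, and use the inequality
\[ C_m\sqrt{|T|\,|\partial T|}\leq\frac{\eps}{2}|T|+\frac{C_m^2}{2\eps}|\partial T|. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finitary}]
Let $C$ be given by Corollary~\ref{cor:extension} for $\eps^2/2$, and let
$\delta=\eps^2/(2C)$. If $|\partial T|\leq\delta|T|$, then for some fixed $w$
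the $\nu$-average over $y$ of $d_T(\rho_T(y,w),w)$ is at most $\eps^2|T|$. By
Markov's inequality this distance is at most $\eps|T|$ outside a set of measure
at most $\eps$. Replace $y|_T$ by $\rho_T(y,w)$. The result is a solution by
Lemma~\ref{lem:glue}, applied to the partition into $T$ and singletons.
\end{proof}

\section{Random Marker Regions in Amenable Groups}\label{sec:markers}

Let $F\subseteq\Gamma$ be finite and nonempty. Fix a linear order on $F$, and a
linear order on $\Lambda^T$ for each $T\subseteq F^{-1}$. The following rule
for choosing markers is the familiar minimum hash (cf.\ \cite{Bro}).

\begin{defn}
Let $u\in[0,1]^\Gamma$ and $v\in\Lambda^\Gamma$.
\begin{enumerate}
\item The {\em marker} of $\gamma\in\Gamma$ is $h_u(\gamma)=a\gamma$, where $a$
is the first element of $F$ which minimizes $u(a\gamma)$.
\item The {\em regions} are the nonempty fibers of $h_u$. The region with
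marker $h$ has the form $Th$ for some $T\subseteq F^{-1}$, which we call its
{\em shape}.
\item The labeling $L_{u,v}\in\Lambda^\Gamma$ is defined by
$L_{u,v}(\gamma)=v(\gamma\, h_u(\gamma)^{-1})$.
\item $R_{u,v}$ is the repair operator of the partition into regions and the
labeling $L_{u,v}$. On a region $Th$ with marker $h$ we use the order on
$\Lambda^{Th}$ obtained by translating the order on $\Lambda^T$.
\end{enumerate}
\end{defn}

Thus $L_{u,v}$ carries a translate of the one pattern $v|_{F^{-1}}$ at each
marker, cut down to the region of that marker. The definitions are equivariant
in $u$ and $y$: for all $\gamma\in\Gamma$,
\begin{equation}\label{eq:equivariant}
L_{\gamma\cdot u,v}=\gamma\cdot L_{u,v}\quad\mbox{and}\quad
R_{\gamma\cdot u,v}(\gamma\cdot y)=\gamma\cdot R_{u,v}(y).
\end{equation}
The region containing $\gamma$ is a subset of $F^{-1}F\gamma$, and this region
and its marker are determined by the values of $u$ on $FF^{-1}F\gamma$. This
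gives the following lemma.

\begin{lem}\label{lem:local}
Let $N\subseteq\Gamma$ be finite and let $N'=F^{-1}FN$. Then $L_{u,v}|_N$ is
determined by $v$ and $u|_{FN'}$, and $R_{u,v}(y)|_N$ is determined by $v$,
$u|_{FN'}$ and $y|_{N'}$.
\end{lem}

\begin{lem}\label{lem:onescale}
Suppose $\Gamma$ is amenable. Let $u$, $v$ and $y$ be independent, where $u$
has the product Lebesgue measure as its law, and $v$ and $y$ have law $\nu$.
For every finite $N\subseteq\Gamma$ and $\eps>0$ there is a choice of $F$ such
that
\begin{enumerate}
\item[(i)] the law of $L_{u,v}|_N$ is within total variation distance $\eps$ of
the law of $y|_N$;
\item[(ii)] with probability at least $1-\eps$, $R_{u,v}(y)$ agrees with
$L_{u,v}$ on $N$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $N\neq\varnothing$. Let $C$ be given by
Corollary~\ref{cor:extension} for $\eps'=\eps/(2|N|)$, and let
$K=N\cup WW^{-1}$. By amenability, choose $F$ so that
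$$ \beta=\sum_{\gamma\in K}\frac{|F\gamma\sd F|}{|F|}\leq\min\{\eps,\eps'/C\}. $$
Almost surely $u$ is injective. In that case $h_u(\gamma)=h_u(1)$ iff the
minimum of $u$ on $F\gamma\cup F$ is attained in $F\gamma\cap F$. Hence $K$ is
contained in a single region with probability at least $1-\beta$.

If $N$ is contained in the region with marker $h$, then $L_{u,v}$ agrees with
$h^{-1}\cdot v$ on $N$. Since $\nu$ is invariant and $v$ is independent of $u$,
this proves (i).

For (ii), let $T\subseteq F^{-1}$ be nonempty. The probability $q_T$ that $h$ is
the marker of a region of shape $T$ does not depend on $h$. For $t\in T$ let
$E_{T,t}$ be the event that $t^{-1}$ is the marker of a region of shape $T$.
The point $1$ lies in exactly one region, so the events $E_{T,t}$ partition the
probability space. Moreover, $1$ is on the boundary of its region iff $E_{T,t}$
holds for some $T$ and some $t\in\partial T$, and in that case $WW^{-1}$ meets
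two regions. It follows that
$$ \sum_Tq_T|T|=1\quad\mbox{and}\quad\sum_Tq_T|\partial T|\leq\beta. $$
Let $e_T(t)$ be the probability that $\rho_T(y,v)(t)\neq v(t)$. On $E_{T,t}$ we
have $L_{u,v}(1)=v(t)$ and $R_{u,v}(y)(1)=\rho_T(t^{-1}\cdot y,v)(t)$. The event
$E_{T,t}$ depends only on $u$, and $\nu$ is invariant. Thus by
Corollary~\ref{cor:extension}, the probability that
$R_{u,v}(y)(1)\neq L_{u,v}(1)$ is
$$ \sum_Tq_T\sum_{t\in T}e_T(t)\leq\sum_Tq_T\big(\eps'|T|+C|\partial T|\big)
\leq\eps'+C\beta\leq\frac{\eps}{|N|}. $$
By \eqref{eq:equivariant} the same bound holds at every point of $\Gamma$.
Summing over $N$ gives (ii).
\end{proof}

\section{Measurable Solutions for Amenable Groups}\label{sec:amenable}

We prove the first part of Theorem~\ref{thm:main} in a form which does not
mention a measure on $X$.

\begin{thm}\label{thm:random}
Let $\Gamma$ be a countable amenable group with a free Borel action on a
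standard Borel space $X$, and let $\Pi\in\FIID(\Gamma)$. There are a standard
probability space $\Theta$ and a Borel map $f\colon\Theta\times X\to\Lambda$
such that for every $x\in X$, for almost every $\theta\in\Theta$, the function
$f(\theta,\cdot)$ is correct at all points of the orbit of $x$.
\end{thm}

\begin{proof}
We first work on $\Gamma$. Let $N_1=W$. Given $N_k$, let $F_k$ be given by
Lemma~\ref{lem:onescale} for $N_k$ and $\eps=2^{-k}$, and let
$$ N_{k+1}=F_k^{-1}F_kN_k,\qquad M_k=F_kN_{k+1}. $$
Consider a sequence $\sigma=(u_k,v_k)_{k\geq1}$ with $u_k\in[0,1]^\Gamma$ and
$v_k\in\Lambda^\Gamma$. Let $L_k=L_{u_k,v_k}$ and $R_k=R_{u_k,v_k}$, both
formed using $F_k$. By Lemmas~\ref{lem:glue} and \ref{lem:local}, $R_k$ maps
solutions to solutions and $R_k(y)|_{N_k}$ depends on $y$ only through
$y|_{N_{k+1}}$. Call $\sigma$ {\em good} if conditions (A$_k$) and (B$_k$) of
Lemma~\ref{lem:converge} hold for all sufficiently large $k$. This is a Borel
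property. By Lemma~\ref{lem:local} we have the following key fact.
\begin{itemize}
\item[($*$)] Whether $\sigma$ is good depends only on the sequence
$(u_k|_{M_k},v_k)_{k\geq1}$.
\end{itemize}

We claim that $\sigma$ is almost surely good if all the $u_k$ and $v_k$ are
independent, with the laws of $u$ and $v$ in Lemma~\ref{lem:onescale}. By part
(i) of that lemma, (A$_k$) fails with probability at most $2^{-k}$. Next,
$L_{k+1}|_{N_{k+1}}$ is independent of $(u_k,v_k)$, and its law is within
$2^{-k-1}$ of the marginal of $\nu$ on $N_{k+1}$. Condition (B$_k$) involves
$L_{k+1}$ only through this restriction. So by part (ii), (B$_k$) fails with
probability at most $2^{-k}+2^{-k-1}$. The claim follows from the
Borel--Cantelli lemma.

We now pass to $X$. For each $k$, join $x$ to $\gamma\cdot x$ for all
$\gamma\in M_kM_k^{-1}\setminus\{1\}$. This is a Borel graph of bounded degree,
so by \cite[Proposition 4.6]{KST} it has a Borel proper coloring
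$c_k\colon X\to\N$. By freeness, for every $x$ the map
$\gamma\mapsto c_k(\gamma\cdot x)$ is injective on $M_k$.

Let a point $\theta\in\Theta$ consist of numbers $\theta_k(i)\in[0,1]$, for
$k\geq1$ and $i\in\N$, together with labelings $v_k\in\Lambda^\Gamma$. These
are all independent, each $\theta_k(i)$ is uniform, and each $v_k$ has law
$\nu$. For $x\in X$ define
$$ u^x_k(\gamma)=\theta_k(c_k(\gamma\cdot x)),\qquad\sigma^x=(u_k^x,v_k)_{k\geq1}. $$
For fixed $x$, the sequence $(u^x_k|_{M_k},v_k)_{k\geq1}$ has the same law as in
the claim. By ($*$), $\sigma^x$ is good for almost every $\theta$. As $\Gamma$
is countable, for almost every $\theta$ the sequences $\sigma^{\gamma\cdot x}$
are good for all $\gamma$.

Let $g_k^x=R_1\cdots R_{k-1}(L_k)$ be computed from $\sigma^x$, and let
$f_k(\theta,x)=g^x_k(1)$. The maps $f_k$ are Borel. Since
$u_k^{\gamma\cdot x}=\gamma\cdot u_k^x$, it follows from \eqref{eq:equivariant}
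that
$$ f_k(\theta,\gamma\cdot x)=g_k^x(\gamma). $$
Let $f(\theta,x)$ be the eventual value of $f_k(\theta,x)$ if there is one, and
a fixed label otherwise. If $\sigma^x$ is good, then by
Lemma~\ref{lem:converge} the patterns $g_k^x|_W$ are eventually equal to one
element of $\sA$. Thus $f(\theta,\cdot)$ is correct at $x$. The theorem follows.
\end{proof}

\begin{cor}\label{cor:amenable}
If $\Gamma$ is a countable amenable group, then $\FIID(\Gamma)=\MEAS(\Gamma)$.
\end{cor}

\begin{proof}
Let $\Pi$, $X$ and $f$ be as in Theorem~\ref{thm:random}, and let $\mu$ be any
Borel probability measure on $X$. By Fubini's theorem there is $\theta$ such
that $f(\theta,\cdot)$ is a solution on an invariant $\mu$-conull Borel set. On
each remaining orbit choose a base point and copy a fixed element of $Y_\Pi$.
The result is a $\mu$-measurable solution. The other inclusion is immediate
from the definitions.
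\end{proof}

\section{Measurable Solutions on Hyperfinite Graphings}\label{sec:graphings}

Let $G$ be a Borel graph of bounded degree on a standard probability space
$(X,\mu)$. We write $[x]$ for the component of $x$ and $B_r(x)$ for the ball of
radius $r$, and we let $b_r=\max_x|B_r(x)|$. We call $G$ a {\em graphing} if
every Borel partial injection which moves points within their components
preserves $\mu$. A graphing is {\em hyperfinite} if, on an invariant conull
set, its connectedness relation is an increasing union of Borel equivalence
relations with finite classes.

\begin{defn}
A {\em local problem} on $G$ consists of a finite set $\Lambda$ and a Borel
assignment of sets $\sA_x\subseteq\Lambda^{B_1(x)}$ to the points $x\in X$. It
gives a constraint system on each component.
\begin{enumerate}
\item A {\em measurable solution} is a Borel map $X\to\Lambda$ which is a
solution on $[x]$ for almost every $x$.
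\item A {\em factor of iid solution} is a Borel map
$(x,\omega)\mapsto\varphi(x,\omega)\in\Lambda$, defined for
$\omega\in2^{[x]\times\N}$, such that for almost every $x$ and almost every
$\omega$ the map $t\mapsto\varphi(t,\omega)$ is a solution on $[x]$.
\end{enumerate}
\end{defn}

In (2), the space of pairs $(x,\omega)$ gets its Borel structure from any Borel
enumeration of the components, and $\omega$ has the fair coin measure.
Constraints of larger radius are handled by passing to a power of $G$. Since
$\sA_x$ may depend on $x$, problems with Borel inputs are included.

For the rest of this section let $G$ be a hyperfinite graphing and let
$\varphi$ be a factor of iid solution. After discarding an invariant null set,
we may assume that for every $x$ the law $\nu_x$ of $t\mapsto\varphi(t,\omega)$
is concentrated on solutions. Note that $\nu_x$ depends only on $[x]$. Fix a
Borel linear order on $X$ and a linear order on $\Lambda$, and order each
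$\Lambda^T$ lexicographically.

Let $\sP$ be a Borel partition of $X$ into finite subsets of components, and
let $\theta\in[0,1)$. For $T\in\sP$ with $T\subseteq[x]$, divide $[0,1)$ into
consecutive intervals indexed by $\Lambda^T$, with lengths given by the
marginal of $\nu_x$ on $T$. Let $L_\theta|_T$ be the index of the interval which
contains $\theta$. Then $L_\theta(x)$ is a Borel function of $(\theta,x)$, and
for uniform $\theta$ the law of $L_\theta|_T$ is that marginal. Let $R_\theta$
be the repair operator of $(\sP,L_\theta)$, acting on each component.

\begin{lem}\label{lem:onescale2}
For all $r\geq1$ and $\eps>0$ there is such a partition $\sP$, whose elements
have uniformly bounded diameter in $G$, with the following property. Choose $x$
according to $\mu$, then $y$ according to $\nu_x$, and choose $\theta$
uniformly and independently. Then each of the following has probability at
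least $1-\eps$:
\begin{enumerate}
\item[(i)] $B_r(x)$ is contained in an element of $\sP$;
\item[(ii)] $R_\theta(y)$ agrees with $L_\theta$ on $B_r(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi(x,\omega)$ be the first most likely value of $\varphi(x,\omega)$,
given $x$ and the bits in $B_\ell(x)\times\{0,\dots,\ell-1\}$. Let $\eta(x)$ be
the probability over $\omega$ that $\psi(x,\omega)\neq\varphi(x,\omega)$. By
martingale convergence we may fix $\ell$ with $\int\eta\,d\mu\leq\eps/(4b_r)$.
Theorem~\ref{thm:extension} then applies on every component, with
$m=\ell b_\ell$.

Choose $0<\delta\leq\eps$ with $C_m\sqrt\delta\leq\eps/(2b_r)$. By
hyperfiniteness there is a Borel partition into finite subsets of components
such that $B_{r+2}(x)$ lies in one element for all $x$ outside a set of measure
less than $\delta/2$. The elements of sufficiently large diameter cover a set
of measure less than $\delta/2$; break them into singletons, and call the
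result $\sP$. Then (i) holds. Also, $\bigcup_{T\in\sP}\partial T$ has measure at
most $\delta$, since a point of $\partial T$ is within distance $2$ of the
complement of $T$.

Let $T_x$ be the element of $\sP$ containing $x$, and let $e(x)$ be the
probability over $y$ and $\theta$ that $R_\theta(y)(x)\neq L_\theta(x)$. Because
$G$ is a graphing, averaging a function over the sets $T_x$ does not change its
integral. Thus Theorem~\ref{thm:extension} and Jensen's inequality give
$$ \int e\,d\mu\leq2\int\eta\,d\mu+C_m\int\sqrt{\frac{|\partial T_x|}{|T_x|}}\,d\mu(x)
\leq2\int\eta\,d\mu+C_m\sqrt\delta\leq\frac{\eps}{b_r}. $$
Using the graphing property again, the probability that (ii) fails is at most
\[ \int\sum_{t\in B_r(x)}e(t)\,d\mu(x)=\int|B_r(t)|\,e(t)\,d\mu(t)\leq\eps. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphing}]
Let $r_1=1$. Given $r_k$, let $\sP_k$ be given by Lemma~\ref{lem:onescale2} for
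$r_k$ and $2^{-k}$, and let $r_{k+1}$ be $r_k$ plus a bound for the diameters of
the elements of $\sP_k$. Let $\theta_1,\theta_2,\dots$ be independent and
uniform, and let $L_k$ and $R_k$ be defined from $\sP_k$ and $\theta_k$. Choose
$x$ independently according to $\mu$, and consider Lemma~\ref{lem:converge} with
$V=[x]$ and $N_k=B_{r_k}(x)$. The locality hypothesis holds by the choice of
$r_{k+1}$.

If $N_k$ is contained in an element of $\sP_k$, then the law of $L_k|_{N_k}$ is
the marginal of $\nu_x$ on $N_k$. So (A$_k$) fails with probability at most
$2^{-k}$. The same observation for $k+1$, together with the independence of
$\theta_k$ and $\theta_{k+1}$ and Lemma~\ref{lem:onescale2}(ii), shows that
(B$_k$) fails with probability at most $2^{-k}+2^{-k-1}$. By the
Borel--Cantelli lemma and Fubini's theorem, we can fix $(\theta_k)_{k\geq1}$ so
that for almost every $x$ both conditions hold for all sufficiently large $k$.
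The Borel functions $R_1\cdots R_{k-1}(L_k)$ then stabilize on $B_1(x)$ to an
element of $\sA_x$, for almost every $x$. In a graphing the saturation of a
null set is null, so their limit is a measurable solution.
\end{proof}

\section{Perfect Matchings for Actions of $\F_n$}\label{sec:free}

Let $n\geq2$ and let $s_1,\dots,s_n$ be free generators of $\F_n$. The {\em
perfect matching problem} has labels $s_1^{\pm1},\dots,s_n^{\pm1}$, and $f$ is
correct at $x$ if $f(f(x)\cdot x)=f(x)^{-1}$. Lyons and Nazarov \cite{LN} proved
that every bipartite Cayley graph of a nonamenable group has a factor of iid
perfect matching. Hence this problem is in $\FIID(\F_n)$.

Let $\lambda$ be Lebesgue measure on $[0,1)$. Let $\Aut$ be the Polish group of
automorphisms of $([0,1),\lambda)$ with the weak topology. We identify a measure
preserving action of $\F_n$ with a tuple $(S_1,\dots,S_n)\in\Aut^n$.

\begin{thm}\label{thm:generic}
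A comeager set of actions in $\Aut^n$ are essentially free and have no
measurable perfect matching.
\end{thm}

A {\em dyadic permutation of rank $m$} is an element of $\Aut$ which permutes,
by translations, the set $Y_m$ of dyadic intervals of length $2^{-m}$. By the
weak approximation theorem \cite{Hal}, the dyadic permutations are dense in
$\Aut$. So for each nonempty open $O\subseteq\Aut^n$ and all sufficiently large
$m$ there are dyadic permutations $P_1,\dots,P_n$ of rank $m$ and $\delta>0$
such that $O$ contains every tuple with
\begin{equation}\label{eq:nbhd}
\lambda(S_iD\sd P_iD)<\delta\quad\mbox{for all }i\leq n\mbox{ and }D\in Y_m.
\end{equation}
Given a finite set $J$, we cut each $D\in Y_m$ into $|J|$ equal subintervals,
and in this way regard permutations of $Y_m\times J$ as elements of $\Aut$.

\begin{lem}\label{lem:height}
Let $P$ be a permutation of a finite set $Y$, and let $\chi\colon Y\to\Z$
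satisfy $\sum_y\chi(y)=0$ and $|\chi|\leq M$. Let $N\geq M$ and
$J=\{-N,\dots,N\}$. There is a permutation $S$ of $Y\times J$ such that
\begin{enumerate}
\item[(i)] $S(y,j)=(Py,\chi(y)-j)$ for all but at most $M|Y|$ pairs $(y,j)$;
\item[(ii)] whenever $S(y,j)=(y',j')$, we have $|j+j'|\leq M$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $S$ by the formula in (i) whenever $\chi(y)-j\in J$. This is a partial
injection. For given $y$, let $J_y$ be the set of $j\in J$ with
$\chi(y)-j\notin J$. If $\chi(y)\geq0$, then $J_y$ consists of the $\chi(y)$
least elements of $J$, and we call these {\em low}. If $\chi(y)<0$, it consists
of the $|\chi(y)|$ greatest elements, and we call these {\em high}. The pairs
missing from the domain are the $(y,j)$ with $j\in J_y$. Since
$j\mapsto\chi(y)-j$ is an involution of $\Z$, the pairs missing from the range
are the $(Py,j)$ with $j\in J_y$.

As $\chi$ has sum zero, there are $\frac12\sum_y|\chi(y)|$ missing pairs of each
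of the two kinds, both in the domain and in the range. Extend $S$ by sending
the low pairs bijectively to the high ones, and the high pairs bijectively to
the low ones. The sum of a low value and a high value has absolute value less
than $M$.
\end{proof}

Let $\sD$ be the countable set of integer valued dyadic step functions with
integral zero. For $\chi\in\sD$, $k\leq n$ and $\eps>0$, let $U(\chi,k,\eps)$ be
the set of tuples for which there is a bounded measurable function $g$ with
$$ \|g+g\circ S_k-\chi\|_1<\eps\quad\mbox{and}\quad\|g+g\circ S_i\|_1<\eps
\ \mbox{ for all }i\neq k. $$

\begin{lem}\label{lem:dense}
Each $U(\chi,k,\eps)$ is open and dense.
\end{lem}

\begin{proof}
For fixed $g$, the map $S\mapsto g\circ S$ is continuous from $\Aut$ to $L^1$,
so the set is open. Let $O$, $m$, $P_i$ and $\delta$ be as in \eqref{eq:nbhd},
with $m$ so large that $\chi$ is constant on each element of $Y_m$. Let
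$M=\max|\chi|$, let $N\geq M$, and let $J=\{-N,\dots,N\}$. Let $S_k$ be given by
Lemma~\ref{lem:height} for $P_k$ and $\chi$. For $i\neq k$ let
$S_i(D,j)=(P_iD,-j)$. Finally let $g(D,j)=j$.

For $i\neq k$ we have $g+g\circ S_i=0$ and $S_iD=P_iD$. The exceptional pairs in
Lemma~\ref{lem:height}(i) form a set of measure at most $M/(2N+1)$. The function
$g+g\circ S_k-\chi$ vanishes off this set and is bounded by $2M$. Hence
$$ \|g+g\circ S_k-\chi\|_1\leq\frac{2M^2}{2N+1}\quad\mbox{and}\quad
\lambda(S_kD\sd P_kD)\leq\frac{2M}{2N+1}. $$
For large $N$ the tuple belongs to $O\cap U(\chi,k,\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
That the generic action is essentially free is well known, and we recall the
reason. Let $\gamma\in\F_n\setminus\{1\}$ and $\eps>0$. Consider the actions for
which some finite measurable partition $\sQ$ satisfies
$\sum_{Q\in\sQ}\lambda(Q\cap\gamma\cdot Q)<\eps$. They form an open set, and in
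each of them the fixed points of $\gamma$ have measure less than $\eps$. To see
that the set is dense, take a finite quotient $J$ of $\F_n$ in which $\gamma$ is
nontrivial. In \eqref{eq:nbhd} let $S_i(D,j)=(P_iD,s_ij)$, and partition
according to $j$.

By Lemma~\ref{lem:dense} it remains to show that an action which belongs to
$U(\chi,k,\eps)$ for all $\chi$, $k$ and rational $\eps>0$ has no measurable
perfect matching. Suppose $f$ is one, and let $A_i=f^{-1}(s_i)$ and
$a_i=\lambda(A_i)$. The sets $A_1,S_1A_1,\dots,A_n,S_nA_n$ partition $[0,1)$ up
to a null set. Hence $\sum_ia_i=1/2$, and for every bounded measurable $g$,
$$ \sum_i\int_{A_i}(g+g\circ S_i)\,d\lambda=\int g\,d\lambda
=\sum_ia_i\int(g+g\circ S_i)\,d\lambda. $$
In other words,
$$ \sum_i\int(1_{A_i}-a_i)(g+g\circ S_i)\,d\lambda=0. $$
Taking $g$ to be a witness for $U(\chi,k,\eps)$, we obtain
$\left|\int(1_{A_k}-a_k)\chi\,d\lambda\right|\leq n\eps$. Therefore
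$\int_{A_k}\chi\,d\lambda=0$ for all $\chi\in\sD$. Applying this to
$\chi=1_D-1_{D'}$ with $D,D'\in Y_m$, we see that
$\lambda(A_k\cap D)=a_k\lambda(D)$ for all dyadic intervals $D$. The same then
holds for all measurable sets $D$, and the choice $D=A_k$ gives
$a_k\in\{0,1\}$. As $k$ was arbitrary, this contradicts $\sum_ia_i=1/2$.
\end{proof}

\begin{cor}\label{cor:free}
If a countable group $\Gamma$ has a subgroup isomorphic to $\F_2$, then
$\FIID(\Gamma)\neq\MEAS(\Gamma)$.
\end{cor}

\begin{proof}
Regard the perfect matching problem $\Pi$ of the subgroup $\F_2$ as a local
problem on $\Gamma$. The restriction map $[0,1]^\Gamma\to[0,1]^{\F_2}$ is
measure preserving and $\F_2$-equivariant. Composing it with the solution of
Lyons and Nazarov shows that $\Pi\in\FIID(\Gamma)$.

By Theorem~\ref{thm:generic} there is a free Borel action of $\F_2$ on a conull
Borel set $X\subseteq[0,1)$ with no $\lambda$-measurable solution. Let $X'$ be
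the quotient of $\Gamma\times X$ by the identifications
$(\gamma s,x)\sim(\gamma,s\cdot x)$, $s\in\F_2$. This is a countable disjoint
union of copies of $X$, and left multiplication is a free Borel action of
$\Gamma$ on it. Give $X'$ the measure $\lambda$ carried by the copy
$\{1\}\times X$. A measurable solution on $X'$ would restrict to a measurable
solution on $X$.
\end{proof}

Corollaries~\ref{cor:amenable} and \ref{cor:free} together give
Theorem~\ref{thm:main}.

\section{Further Remarks}\label{sec:remarks}

For amenable groups, the class $\MEAS(\Gamma)$ does not change if we consider
only invariant measures, since the resulting class lies between $\MEAS(\Gamma)$
and $\FIID(\Gamma)$. It also follows that every local problem on $\Z^n$ with a
finitary factor of iid solution belongs to $\MEAS(\Z^n)$. For $n\geq2$ this
inclusion is strict by \cite{BBLW}.

Two natural strengthenings of Corollary~\ref{cor:amenable} are false. First,
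the null set cannot be avoided, as \cite{BBLW} gives problems in $\MEAS(\Z^n)$,
$n\geq2$, which do not always have Borel solutions. Second, the finite type
assumption, which we used through Lemma~\ref{lem:glue}, cannot be dropped. By
the Jewett--Krieger theorem \cite{Kri} there is a uniquely ergodic
$\Z$-subshift whose invariant measure is isomorphic to a Bernoulli shift of
positive entropy. An irrational rotation has entropy zero, so it admits no
measurable equivariant map into this subshift.

By the Tits alternative \cite{Tits}, Theorem~\ref{thm:main} shows that a
finitely generated linear group $\Gamma$ satisfies
$\FIID(\Gamma)=\MEAS(\Gamma)$ iff it is amenable. Our arguments do not apply to
nonamenable groups without nonabelian free subgroups.

\begin{ques}
Is $\FIID(\Gamma)\neq\MEAS(\Gamma)$ for every countable nonamenable group
$\Gamma$?
\end{ques}

\end{document}
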